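\documentclass[11pt, a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathrsfs}
\usepackage{esint}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\usepackage[a4paper, margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{\mathbb{R}^{n}}
\newcommand{\RN}{\mathbb{R}^{N}}
\newcommand{\M}{\mathbb{R}^{N\times n}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\wc}{\rightharpoonup}
\newcommand{\LL}{\mathrm{L}}
\newcommand{\WW}{\mathrm{W}}
\newcommand{\CC}{\mathrm{C}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\TT}{\mathcal{T}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
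\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Stable singularities]{Stable singularities for minimizers of convex and polyconvex variational integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that generic regularity fails for vectorial variational integrals. Provided the maps have enough components, an open and dense set of smooth uniformly convex integrands in dimension $n\geq 3$ has singular minimizers for an open set of boundary data. For strongly polyconvex integrands the same holds in every dimension $n\geq 2$, with singular sets of dimension arbitrarily close to $n$.
\end{abstract}

\keywords{Generic regularity, partial regularity, singular set, polyconvexity}

\maketitle

\section{Introduction}
It has been known since the late 1960s that minimizers of regular variational integrals can be singular when the unknown is vector-valued. Much of the later theory is devoted to estimating the set where this happens. A basic example is the one-homogeneous map
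\begin{equation}\label{cone}
u_0(x)=\frac{x\otimes x}{|x|}-\frac{|x|}{n}\,I .
\end{equation}
Developing a construction of Ne\v{c}as \cite{Ne77}, \v{S}ver\'ak and Yan \cite{SY00} showed that it minimizes a smooth uniformly convex integral in dimension $n\geq 3$. Further convex examples are given in \cite{SY02,MS}, and Guerra and Tione \cite{GT} recently found a singular minimizer of a smooth strongly polyconvex integral in the plane.

In these examples the integrand and the boundary values are tuned to each other. In a model from continuum mechanics neither is known exactly. One therefore wants to know whether singularities can be observed at all, or whether a small perturbation of the data removes them. The second alternative is called generic regularity. It holds for area-minimizing hypersurfaces in dimension eight \cite{HS,Sm} and for the obstacle problem in low dimensions \cite{FRS}. Singularities of harmonic maps into a sphere do persist \cite{HL}, but they are protected by a degree, and no such protection is available when the target is $\RN$. The purpose of this paper is to show that singularities persist nevertheless, and that they do so for most integrands.

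We first fix the set-up. Let $\Omega\subset\Rn$ be a bounded Lipschitz domain. For a continuous integrand $F\colon\M\to\R$ of quadratic growth we minimize
\begin{equation}\label{functional}
\mathfrak{F}[v]=\int_\Omega F(Dv)\,\dd x
\end{equation}
over a Dirichlet class $\WW^{1,2}_g=g+\WW^{1,2}_0(\Omega,\RN)$. As perturbations of $F$ we admit Carath\'eodory integrands $\tilde F=\tilde F(x,v,z)$, and we measure distances in the norm
$$
\|\tilde F\|=\sup_{x,v,z}\frac{|\tilde F(x,v,z)|}{1+|z|^2}.
$$
We count as singular only the points at which the gradient oscillates at all small scales:
\begin{equation}\label{sing}
\Sing(u)=\Bigl\{x_0\in\Omega:\ \liminf_{s\searrow0}\fint_{B_s(x_0)}|Du-(Du)_{B_s(x_0)}|^2\,\dd x>0\Bigr\}.
\end{equation}

When $F$ is smooth and strongly quasiconvex, minimizers are smooth off a closed null set by the theorem of Evans \cite{Ev}, see also \cite{AF}. Kristensen, Prosinski and Strong \cite{KPS} have extended this theorem to integrals of mixed smoothness, of which \eqref{functional} is the case $\mathbf{a}=(1,\dots,1)$. The singular set has Hausdorff dimension less than $n$. This was proved for Lipschitz minimizers by Kristensen and Mingione \cite{KM}, and without the Lipschitz assumption by De Filippis, Kristensen, Mingione and Strong \cite{DKMS}. These results concern all boundary data, and they leave open whether more is true for typical data. To our knowledge no singular minimizer of a smooth convex or quasiconvex integral was known to survive all small perturbations.

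\begin{definition}\label{def:stable}
An integrand $F$ has \emph{stable singularities} if there are a Lipschitz map $g_0$ and $\ep>0$ with the following property. Whenever
$$
\|\tilde F-F\|<\ep\qquad\text{and}\qquad\|g-g_0\|_{\WW^{1,2}(\Omega)}<\ep,
$$
every minimizer $u$ of $\int_\Omega\tilde F(x,v,Dv)\,\dd x$ on $\WW^{1,2}_g$ has $\Sing(u)\neq\emptyset$. The stable singularities have \emph{dimension at least $d$} if moreover $\dim_{\mathcal H}\Sing(u)\geq d$ for all these minimizers.
\end{definition}

We consider the following hypotheses on $F$:
\begin{enumerate}[(H1)]
\item $F$ is of class $\CC^\infty$ and $F''$ is bounded.
\item $F-\ell|\cdot|^2$ is convex for some $\ell>0$.
\item $F-\ell|\cdot|^2$ is polyconvex for some $\ell>0$.
\end{enumerate}
Let $\mathscr{C}$ be the class of integrands satisfying (H1), (H2), and $\mathscr{P}$ the class of those satisfying (H1), (H3). Both carry the norm $\|\cdot\|$. For integrands in either class minimizers exist, and the partial regularity theorems above apply. Our main results are:

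\begin{theorem}\label{thm:convex}
Let $n\geq3$ and $N\geq\frac12n(n+1)-1$. The integrands with stable singularities form an open and dense subset of $\mathscr{C}$.
\end{theorem}

\begin{theorem}\label{thm:poly}
Let $n\geq2$, $N\geq7n^2+3n+2$ and $0\leq d<n$. The integrands with stable singularities of dimension at least $d$ form an open and dense subset of $\mathscr{P}$.
\end{theorem}

Thus generic regularity fails already for maps from $\R^3$ to $\R^5$ and uniformly convex integrands. For polyconvex integrands, passing to generic data does not even gain a fixed amount in the dimension of the singular set. In both theorems the dense set contains real-analytic integrands.

The restriction $n\geq3$ in Theorem \ref{thm:convex} is necessary, by Morrey's regularity theorem in the plane. Since the perturbations in Definition \ref{def:stable} need only be small in $\|\cdot\|$, the singularities are also stable in every finer topology. Density, on the other hand, fails in the topology of uniform convergence of $F''$, because integrands whose Hessian is uniformly close to the identity have smooth minimizers. We have not tried to optimize $N$, we obtain only one singular point in the convex case, and we do not treat the patterns $\mathbf{a}\neq(1,\dots,1)$ of \cite{KPS}.

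The proofs use the excess decay scheme of partial regularity theory, with a singular model in place of an affine map. The model is \eqref{cone} in the convex case, and a map with a Cantor set of singularities in the polyconvex case. The gradient of the model determines the position relative to the singularity. An autonomous integrand can therefore be made stiff in prescribed directions or on prescribed shells, and this stiffness shields smaller scales from perturbations. The use of a quadratic null Lagrangian for \eqref{cone} is due to \cite{SY00}, and the rigidity estimate of Section 4 is in the spirit of \cite{FJM}. The models are constructed in Section 2 and the linear estimates are proved in Section 3.

\subsection{Notation}
We write $B_s=B_s(0)$ and $\Sp=\p B_1$, and $(v)_E=\fint_Ev\,\dd x$ for the mean. A homothety is a map $g(x)=\lambda x+c$ with $\lambda>0$, and $|g-\id|=|\lambda-1|+|c|$. We put $u^g=\lambda^{-1}u\circ g$, so that $Du^g=Du\circ g$. Both models contain a large parameter $\Lambda$. We write $A\lesssim B$ if $A\leq CB$ with a constant that depends neither on $\Lambda$ nor on the maps involved. Constants denoted by $C$ may depend on $\Lambda$ unless the contrary is stated.

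\section{Preliminary results}

\subsection{Null Lagrangians and two standard lemmas}
A \emph{quadratic null Lagrangian} $L$ is a linear combination of $2\times2$ minors. It vanishes on rank-one matrices, and $\int L(Du)\,\dd x$ depends only on the boundary values of $u$. Applying this to $\eta(\phi-c)$, with a cut-off function $\eta$ and $c\in\RN$, gives
\begin{equation}\label{null}
\int\eta^2L(D\phi)\,\dd x\leq\frac12\int\eta^2|D\phi|^2\,\dd x+C_L\int|\nabla\eta|^2|\phi-c|^2\,\dd x .
\end{equation}
Call a finitely supported probability measure $\nu$ on $\M$ \emph{admissible at $z$} if it integrates each minor to its value at $z$. In particular $\nu$ has barycentre $z$, and $\int L(\zeta-A)\,\dd\nu(\zeta)=L(z-A)$ for every matrix $A$. An integrand is polyconvex if and only if it satisfies Jensen's inequality for all admissible measures. The polyconvex envelope of an integrand $W\geq0$ at $z$ is the infimum of $\int W\dd\nu$ over the measures admissible at $z$. See \cite[Theorems 5.6 and 6.8]{Da}.

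We use Ne\v{c}as' inequality in the following form \cite{Ne66,AG}. If $Z$ is a bounded connected Lipschitz domain and $1<q<\infty$, then every $f\in\LL^q(Z)$ lies within $C_{Z,q}\|D^2f\|_{\WW^{-2,q}(Z)}$ of an affine function in $\LL^q(Z)$.

\begin{lemma}\label{lem:necas}
Let $n\geq2$ and let $Z,q$ be as above. Given $Y\in\LL^q(Z,\Rn)$ and $v^{kl}\in\WW^{1,q}(Z)$ for $1\leq k\leq l\leq n$, there are $\lambda\in\R$ and $c\in\Rn$ such that
$$
\|Y-\lambda x-c\|_{\LL^q(Z)}\leq C_{Z,q}\sum_{k\leq l}\|\nabla v^{kl}-Y_ke_l-Y_le_k\|_{\LL^q(Z)} .
$$
\end{lemma}
\begin{proof}
Let $s$ be the sum on the right. Taking curls shows that, for $k\neq l$, both $\p_lY_k$ and $\p_kY_k-\p_lY_l$ are $O(s)$ in $\WW^{-1,q}$. Since $\p_k^2Y_k=\p_k(\p_kY_k-\p_lY_l)+\p_l\p_kY_l$, all second derivatives of $Y$ are $O(s)$ in $\WW^{-2,q}$. So $Y$ is within $O(s)$ of an affine map. By the first-order bounds, the matrix of this map is within $O(s)$ of a multiple of $I$.
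\end{proof}

The next lemma is De Giorgi's slicing argument.

\begin{lemma}\label{lem:slice}
Let $\phi_j\wc\phi$ in $\WW^{1,2}(Z)$, let $S_1,S_2,\dots$ be disjoint compact subsets of $Z$, and let $\eta_k\colon\Rn\to[0,1]$ be smooth. Then, along a subsequence in $j$,
$$
\lim_{k\to\infty}\limsup_{j\to\infty}\int_{S_k}\bigl|D\bigl(\eta_k\phi+(1-\eta_k)\phi_j\bigr)\bigr|^2\dd x=0 .
$$
\end{lemma}
\begin{proof}
Assume that $(|D\phi_j|^2+|D\phi|^2)\,\dd x$ converges weakly$^*$ to a finite measure $\mu$. As $\phi_j\to\phi$ in $\LL^2$, the upper limit is at most $3\mu(S_k)$, and $\sum_k\mu(S_k)<\infty$.
\end{proof}

Below we construct integrands $F_0,F_1$ and compact sets $K_0,K_1\subset\M$. A \emph{modification} of $F_i$ is a continuous integrand $F$ such that $F_i\leq F\leq C(1+|\cdot|^2)$ and $F=F_i$ in a neighbourhood of $K_i$.

\subsection{The conical model}
Let $n,N$ be as in Theorem \ref{thm:convex}. Identify the trace-free symmetric $n\times n$ matrices with a subspace of $\RN$, and let $u_0$ be the map \eqref{cone}. Put $A(\omega)=Du_0(\omega)$ for $\omega\in\Sp$, and $K_0=A(\Sp)$. Explicitly,
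$$
A^{ij}_k(\omega)=\delta_{ik}\omega_j+\delta_{jk}\omega_i-\omega_i\omega_j\omega_k-\tfrac1n\delta_{ij}\omega_k .
$$
Consider the quadratic null Lagrangian $L(z)=\sum_{i,j,k}(z^{ij}_jz^{ik}_k-z^{ij}_kz^{ik}_j)$, which involves only the components in this subspace. With $t=\omega\cdot\omega'$, its bilinear form takes the value $(n^2-n+1)t-t^3$ at the pair $A(\omega),A(\omega')$. Hence
\begin{equation}\label{SY}
L\bigl(A(\omega)-A(\omega')\bigr)=(n^2-n-t-t^2)|\omega-\omega'|^2\geq4|\omega-\omega'|^2 .
\end{equation}
So $A$ is an embedding, and $L$ is positive definite on the tangent space $\TT_\omega=\{D^2u_0(\omega)h:h\in\Rn\}$. By homogeneity the matrices in $\TT_\omega$ annihilate $\omega$. By \eqref{SY} and Young's inequality there are $\Lambda_0\geq1$ and $c>0$ such that
\begin{equation}\label{lower}
L(z-A)+\Lambda_0\dist^2(z,K_0)\geq c|z-A|^2\qquad\text{for }A\in K_0,\ z\in\M .
\end{equation}
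Let $\Lambda\geq\Lambda_0$ and $\Pi_\omega=I-\omega\otimes\omega$. Define
\begin{gather*}
|\xi|_\omega^2=\Lambda|\xi\Pi_\omega|^2+\Lambda_0|\xi\omega|^2,\qquad P(z)=\min_{\omega\in\Sp}|z-A(\omega)|_\omega^2,\\
J(\omega,\xi)=\min_{\eta\in\TT_\omega}|\xi-\eta|^2_\omega=\Lambda\dist^2(\xi\Pi_\omega,\TT_\omega)+\Lambda_0|\xi\omega|^2 .
\end{gather*}
We let $F_0$ be the convex envelope of $L+P$.

\begin{lemma}\label{lem:G}
Let $F$ be a convex modification of $F_0$, and put
$$
G(\omega,\xi)=F(A(\omega)+\xi)-L(A(\omega))-L'(A(\omega))\cdot\xi .
$$
Then $c|\xi|^2\leq G(\omega,\xi)\leq C|\xi|^2$, and $t^{-2}G(\omega,t\xi)\to L(\xi)+J(\omega,\xi)$ as $t\searrow0$.
\end{lemma}
\begin{proof}
It suffices to treat $F=F_0$. Then $t^{-2}G(\omega,t\,\cdot)$ is the convex envelope of the function $H_t(\xi)=L(\xi)+t^{-2}P(A(\omega)+t\xi)$. By \eqref{lower} we have $c|\xi|^2\leq H_t(\xi)\leq C|\xi|^2$, which gives the bounds.

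The point $\omega'$ realizing $P(A(\omega)+t\xi)$ satisfies $|\omega'-\omega|\leq Ct|\xi|$. Therefore $H_t$ converges locally uniformly to the quadratic form $H=L+J(\omega,\cdot)$, and $H\geq c|\cdot|^2$. Any tangent plane $l$ of $H$ lies below $c|\cdot|^2$ outside a compact set, so $H_t\geq l-o(1)$ on all of $\M$. Thus the convex envelopes converge to $H$ as well.
\end{proof}

Since $L$ is a null Lagrangian, the two integrals
\begin{equation}\label{shift}
\int F(Du_0+D\phi)\,\dd x\qquad\text{and}\qquad\int G\bigl(\tfrac{x}{|x|},D\phi\bigr)\,\dd x
\end{equation}
differ by a quantity that depends only on the boundary values of $\phi$.

\subsection{The Cantor model}
Let $n,N,d$ be as in Theorem \ref{thm:poly}. Fix $\kappa\in(0,\frac14)$ so small that $r=\frac12-\kappa$ satisfies $r^d>2^{-n}$. For $0\leq\theta\leq10$ let $I_\theta$ be the open interval with centre $0$ and half-length $1-\kappa+\theta\kappa/10$, and put
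$$
Q_\theta=I_\theta^{\,n},\qquad Z(\alpha,\beta)=Q_\beta\setminus\overline{Q_\alpha}.
$$
For $p\in\{\pm\frac12\}^n$ let $T_p(x)=p+rx$. The $2^n$ cubes $T_pQ_{10}$ lie in $Q_0$, at distance at least $2\kappa$ from each other. For a word $w=p_1\cdots p_k$ we write $T_w=T_{p_1}\circ\dots\circ T_{p_k}$ and $|w|=k$.

Removing the two intervals $\pm\frac12+r\overline{I_3}$ from $I_6$ leaves three intervals. A \emph{slab} is a product of one of these, in any position, with $n-1$ copies of $I_6$. There are $3n$ slabs, and their union is the connected Lipschitz domain
$$
O=Q_6\setminus\textstyle\bigcup_pT_p\overline{Q_3}.
$$
For each slab $\Gamma$, with centre $b$, choose a smooth $\chi_\Gamma\colon\Rn\to[0,1]$ that equals $1$ on $\Gamma$, is supported in $Q_7\setminus\bigcup_pT_p\overline{Q_2}$, and satisfies
\begin{equation}\label{mono}
(y_k-b_k)\,\p_k\chi_\Gamma(y)\leq0\qquad\text{for all }y\text{ and }k .
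\end{equation}
A product of one-dimensional cut-off functions will do. Choose also a smooth $\chi\colon\Rn\to[0,1]$ that is supported in $Q_{10}\setminus\bigcup_pT_p\overline{Q_1}$ and equals $1$ on $Q_7\setminus\bigcup_pT_pQ_2$. Define
$$
U(y)=\Bigl(\bigl(\chi(y)y^\alpha\bigr)_{|\alpha|\leq2},\ \bigl(\chi_\Gamma(y)(y-b)\bigr)_\Gamma\Bigr)\in\R^{N_1},\qquad 2N_1=7n^2+3n+2 .
$$
We split $\RN=\R^{N_1}\times\R^{N_1}\times\R^{N-2N_1}$. A prime denotes the first block of a vector or matrix, and $\sigma$ is the map exchanging the first two blocks. The model and its first two generations are
$$
u_1=\Bigl(\sum_{|w|\text{ even}}r^{|w|}U\circ T_w^{-1},\ \sum_{|w|\text{ odd}}r^{|w|}U\circ T_w^{-1},\ 0\Bigr),\qquad v=\Bigl(U,\ \sum_prU\circ T_p^{-1},\ 0\Bigr).
$$
The terms in each sum have disjoint supports, so $u_1$ is Lipschitz. The map $v$ is smooth, and $u_1=v$ on $\Omega_1=\Rn\setminus\bigcup_pT_pQ_0$. Put
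$$
V=Dv,\qquad K_1=V(\Omega_1)\cup\sigma V(\Omega_1),\qquad\Delta(z)=\dist(z,K_1).
$$
On $Q_0$ we have $Du_1\circ T_w=\sigma^{|w|}Du_1$. Almost every point of $Q_0$ lies in $T_w(Q_0\cap\Omega_1)$ for some $w$, so $Du_1\in K_1$ almost everywhere.

For $z\in\M$ let $z^{kl}$ be the row of $z'$ that belongs to the component $\chi y_ky_l$, and let $z^\Gamma$ be the $n\times n$ block of $z'$ that belongs to $\chi_\Gamma(y-b)$. Define a linear map $X\colon\M\to\Rn$ and a seminorm $\rho$ by
$$
X_k(z)=\tfrac12z^{kk}_k,\qquad\rho(z)=\sum_{k\leq l}\bigl|z^{kl}-X_k(z)e_l-X_l(z)e_k\bigr| .
$$
Every $A\in K_1$ has $A'=DU(y)$ for some $y\in\Rn$. We call $A$ \emph{central} if this holds with $\chi(y)=1$.

\begin{lemma}\label{lem:K}
Let $A\in K_1$ and $A'=DU(y)$.
\begin{enumerate}[(i)]
\item If $A$ is central, then $y=X(A)$ and $\rho(A)=0$. If in addition $y\in Q_0$, then $A=V(y)$ and $A\notin\sigma V(\Omega_1)$.
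\item The diagonal entries and the upper left $2\times2$ minor of $I-A^\Gamma$ are nonnegative. Moreover $A^\Gamma=I$ if $y\in\Gamma$, and $A^\Gamma=0$ if $A$ is not central.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Suppose that $DU(\tilde y)=DU(y)$ and $\chi(y)=1$, so that $\nabla\chi(y)=0$. The components $\chi$, $\chi y_1$ and $\chi y_k^2$ give in turn $\nabla\chi(\tilde y)=0$, $\chi(\tilde y)=1$ and $\tilde y=y=X(A)$. Clearly $\rho(A)=0$. If $A=\sigma V(\tilde y)$ with $\tilde y\in\Omega_1$, then $A'=DU(T_p^{-1}\tilde y)$ for some $p$, and so $y=T_p^{-1}\tilde y\notin Q_0$. Thus $y\in Q_0$ forces $A\in V(\Omega_1)$ and $A=V(y)$.

(ii) We have $I-A^\Gamma=(1-\chi_\Gamma)I-(y-b)\otimes\nabla\chi_\Gamma$. The minor in question is
$$
(1-\chi_\Gamma)^2-(1-\chi_\Gamma)\sum_{k=1,2}(y_k-b_k)\p_k\chi_\Gamma .
$$
Now use \eqref{mono} and the fact that $\chi=1$ on the support of $\chi_\Gamma$.
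\end{proof}

The integrand will be soft on the shells $T_pZ(6,7)$ and stiff on the surrounding shells $T_pZ(7,8)$. Let $K_s$ consist of the matrices $V(x)$ and $\sigma V(x)$ with $x\in\bigcup_pT_p\overline{Z(6,7)}$. By Lemma \ref{lem:K}(i), $V(x)\notin K_s$ for $x\in T_pZ(7,8)$. For $\Lambda\geq1$ put
$$
W(z)=\min\bigl\{\Lambda\Delta(z)^2,\ \dist^2(z,K_s)\bigr\},
$$
and let $F_1$ be the polyconvex envelope of $W$. It is invariant under $\sigma$ and vanishes on $K_1$. Since $W\geq\Delta^2$, it dominates the squared distance to the convex hull of $K_1$, and so
\begin{equation}\label{coercive}
|z|^2\lesssim1+F_1(z).
\end{equation}
Finally, we fix a compact neighbourhood $Z_*$ of $\bigcup_pT_p\overline{Z(4,9)}$ inside the open set $Q_0\cap O$.

\section{Linear theory}
We start with the conical model. Let $\mathcal N=\{c+\p_eu_0:c\in\RN,\ e\in\Rn\}$. Its elements are homogeneous of degree zero, and they belong to $\WW^{1,2}(B_1)$ because $n\geq3$. The tangential gradient $\nabla_\Sp f(\omega)$ of a map $f$ on the sphere is regarded as a matrix that annihilates $\omega$.

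\begin{lemma}\label{lem:sphere}
If $f\in\WW^{1,2}(\Sp,\RN)$ is orthogonal to $\mathcal N$ in $\LL^2(\Sp)$, then
$$
\|f\|_{\WW^{1,2}(\Sp)}^2\lesssim\int_\Sp\dist^2(\nabla_\Sp f,\TT_\omega)\,\dd\omega .
$$
\end{lemma}
\begin{proof}
As $L$ is positive definite on $\TT_\omega$, this space contains no matrix of rank one. So the operator sending $f$ to the part of $\nabla_\Sp f$ normal to $\TT_\omega$ has injective symbol. On the compact manifold $\Sp$ its kernel therefore consists of smooth maps, and the estimate holds modulo the kernel. The kernel contains $\mathcal N$, and we must prove the reverse inclusion.

Let $f$ be in the kernel. Then $Df=D^2u_0\,h$ for a smooth tangent field $h$, where $f$ and $h$ are extended with degree zero. Taking the curl shows that $D^2(\Theta\cdot u_0)\,Dh$ is symmetric for every trace-free symmetric $\Theta$. Now
$$
D^2(\Theta\cdot u_0)(\omega)=2\Pi_\omega\Theta\Pi_\omega-(\Theta\omega\cdot\omega)\Pi_\omega ,
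$$
and these matrices exhaust the symmetric matrices that annihilate $\omega$. Hence $\Pi_\omega Dh=\mu(\omega)\Pi_\omega$ for a scalar $\mu$.

It follows that the derivative of $e=h-\mu\omega$ along a tangent vector $a$ has the form $\alpha(a)\omega$. Symmetry of the second derivatives of $e$ gives $\alpha(a)a'=\alpha(a')a$ for all tangent vectors $a,a'$. Since $\dim\Sp\geq2$, we get $\alpha=0$. So $e$ is constant and $Df=D^2u_0\,e=D\p_eu_0$.
\end{proof}

\begin{prop}\label{prop:linear}
Let $\Lambda$ be sufficiently large. Suppose that $\phi\in\WW^{1,2}(B_1,\RN)$ minimizes
$$
\mathcal J(s)=\int_{B_s}J\bigl(\tfrac x{|x|},D\phi\bigr)\,\dd x
$$
with respect to its boundary values, for each $s<1$. Then
$$
\min_{\psi\in\mathcal N}\int_{B_s}|\phi-\psi|^2\,\dd x\leq Cs^{n+3}\int_{B_1}|D\phi|^2\,\dd x\qquad\text{for }0<s<1 .
$$
\end{prop}
\begin{proof}
Write $\phi(s\omega)=\psi_s(\omega)+f_s(\omega)$ with $\psi_s\in\mathcal N$ and $f_s\perp\mathcal N$. Put
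$$
m(s)=\int_\Sp\dist^2(\nabla_\Sp f_s,\TT_\omega)\,\dd\omega ,
$$
so that $\Lambda s^{n-2}m(s)\leq s\mathcal J'(s)$ for almost every $s$. Let $k=(\Lambda/\Lambda_0)^{1/2}$, and compare $\phi$ on $B_s$ with the map $t\omega\mapsto\psi_s(\omega)+(t/s)^kf_s(\omega)$. By Lemma \ref{lem:sphere},
$$
\mathcal J(s)\leq\frac{s^{n-2}}{2k+n-2}\Bigl(\Lambda m(s)+\Lambda_0k^2\|f_s\|^2_{\LL^2(\Sp)}\Bigr)\lesssim\frac1k\,s\mathcal J'(s).
$$
For large $\Lambda$ this gives $\mathcal J(s)\leq s^{n+1}\mathcal J(1)$.

Next, Lemma \ref{lem:sphere} and Hardy's inequality give, with norms in $\LL^2(\Sp)$,
$$
\int_0^s\bigl(\|f_t\|^2+\|\psi_t-\psi_s\|^2\bigr)t^{n-1}\dd t\lesssim\int_0^s\bigl(m(t)+t^2\|\p_t\psi_t\|^2\bigr)t^{n-1}\dd t\lesssim s^2\mathcal J(s).
$$
Here we used that $\p_t\psi_t$ is the projection onto $\mathcal N$ of the radial derivative of $\phi$. The left side equals $\int_{B_s}|\phi-\psi_s|^2\dd x$.
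\end{proof}
From now on $\Lambda$ is fixed in the conical model so that Proposition \ref{prop:linear} holds.

For the Cantor model the linearized constraint at $x\in Z_*$ is the linear map
$$
R_x\xi=\xi-DV(x)[X(\xi)],\qquad\xi\in\M ,
$$
where $DV(x)[h]$ is the derivative of $V$ in the direction $h$.

\begin{lemma}\label{lem:korn}
Let $Z=T_pZ(\alpha,\beta)$ with $4\leq\alpha<\beta\leq9$, and let $1<q<\infty$. For every $\phi\in\WW^{1,q}(Z,\RN)$ there is $h(x)=\lambda x+c$ such that
$$
\|D\phi-DV[h]\|_{\LL^q(Z)}\lesssim\|R_xD\phi\|_{\LL^q(Z)},\qquad|\lambda|+|c|\lesssim\|D\phi\|_{\LL^q(Z)} .
$$
\end{lemma}
\begin{proof}
Let $Y=X(D\phi)$. Since $\chi=1$ on $Z$, the row $kl$ of $R_xD\phi$ is $\nabla\phi^{kl}-Y_ke_l-Y_le_k$. Take $h$ from Lemma \ref{lem:necas} and write $D\phi-DV[h]=R_xD\phi+DV[Y-h]$.
\end{proof}

\section{Auxiliary lemmas}
This section concerns the Cantor model. We show that a map of small energy which is close to the model on one shell is close to it on the shells of the next generation. Minimality is not used here.

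For each slab $\Gamma$ fix a direction $i$ in which its factor is $I_6$, and put $\mu_\Gamma(z)=1-z^\Gamma_{ii}$.

\begin{lemma}\label{lem:pointwise}
There are a constant $C_0$ and quadratic null Lagrangians $L_\Gamma$, all independent of $\Lambda$, with the following properties. The function $\bar\mu_\Gamma=\mu_\Gamma+C_0F_1^{1/2}$ is nonnegative. For every slab $\Gamma$, all $z\in\M$ and $x\in Z_*$, and with $\xi=z-V(x)$:
\begin{enumerate}[(i)]
\item $\rho(z)^2\lesssim F_1(z)+\bar\mu_\Gamma(z)$;
\item $|\xi|^2\lesssim F_1(z)+\bar\mu_\Gamma(z)+|X(z)-x|^2$;
\item $|\xi|^2-L_\Gamma(\xi)\lesssim F_1(z)$ if $x\in\Gamma$;
\item $|R_x\xi|\lesssim F_1(z)^{1/2}+\min\{|\xi|,|\xi|^2\}$;
\item $|R_x\xi|\lesssim(F_1(z)/\Lambda)^{1/2}+C(x,\Lambda)|\xi|^2$ if $x\in T_pZ(7,8)$, where $C(\cdot,\Lambda)$ is locally bounded on this open shell.
\end{enumerate}
\end{lemma}
\begin{proof}
We first consider points $A\in K_1$. Put $\iota(A)=0$ if $A$ is central and $\iota(A)=1$ otherwise. For each $k$ fix some $l\neq k$, and define the null Lagrangian
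$$
L_0(\xi)=\tfrac12\sum_k\bigl(\xi^{kk}_k\xi^{kl}_l-\xi^{kk}_l\xi^{kl}_k\bigr).
$$
It equals $|X(\xi)|^2$ when $\rho(\xi)=0$. Let $A$ be central and $y=X(A)$. Then $L_0(A-V(x))=|y-x|^2$. Also $|A-V(x)|\lesssim|y-x|$, by Lemma \ref{lem:K}(i) if $y\in Q_0$ and because $|y-x|\geq\dist(Z_*,\p Q_0)$ otherwise. As $K_1$ is bounded, there are $C_1,C_2$ such that
\begin{equation}\label{onK}
|A-V(x)|^2\leq C_1L_0(A-V(x))+C_2\,\iota(A)\qquad\text{for all }A\in K_1 .
\end{equation}
Let $m_\Gamma(\xi)$ be the upper left $2\times2$ minor of $\xi^\Gamma$. Lemma \ref{lem:K}(ii) gives
\begin{equation}\label{iota}
\mu_\Gamma(A)\geq\iota(A),\qquad\text{and}\qquad m_\Gamma(A-V(x))\geq\iota(A)\ \text{ if }x\in\Gamma .
\end{equation}
Moreover
\begin{equation}\label{taylor}
|R_x(A-V(x))|\lesssim|A-V(x)|^2 .
\end{equation}
This is Taylor's formula if $A$ is central with $y\in Q_0$. In all other cases $|A-V(x)|$ is bounded below by a positive constant: either $y\notin Q_0$, or $A^\Gamma=0$ while $V(x)^\Gamma=I$ for a slab containing $x$.

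For $\zeta\in\M$ let $A_\zeta$ be a nearest point of $K_1$, and put $L_\Gamma=4C_1L_0+4C_2m_\Gamma$. From \eqref{onK}--\eqref{taylor} and Young's inequality we obtain
\begin{align*}
|\zeta-V(x)|^2-4C_1L_0(\zeta-V(x))&\lesssim\Delta(\zeta)^2+\iota(A_\zeta),\\
|\zeta-V(x)|^2-L_\Gamma(\zeta-V(x))&\lesssim\Delta(\zeta)^2\qquad\text{if }x\in\Gamma,\\
|R_x(\zeta-V(x))|&\lesssim\Delta(\zeta)+|\zeta-V(x)|^2 .
\end{align*}
Let $\nu$ be admissible at $z$. Put $f=\int W\dd\nu\geq\int\Delta^2\dd\nu$ and $\pi=\int\iota(A_\zeta)\,\dd\nu\in[0,1]$. By \eqref{iota} and Lemma \ref{lem:K}(i),
$$
\pi\leq\mu_\Gamma(z)+C_0f^{1/2},\qquad\rho(z)\lesssim\pi+f^{1/2}.
$$
Now integrate the first two of the three inequalities against $\nu$, note that $|L_0(\xi)|\lesssim|X(z)-x|^2+\rho(z)^2$, and let $f\searrow F_1(z)$. This proves $\bar\mu_\Gamma\geq0$ and (i)--(iii).

The second inequality also gives $\int|\zeta-V(x)|^2\dd\nu\lesssim f+|\xi|^2$, since $x$ lies in some slab. Hence the third gives
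\begin{equation}\label{Rbound}
|R_x\xi|\lesssim\int\Delta\,\dd\nu+f+|\xi|^2 .
\end{equation}
Together with $|R_x\xi|\lesssim|\xi|$ this proves (iv) when $F_1(z)\leq1$. When $F_1(z)>1$, (iv) follows from \eqref{coercive}.

Finally let $x\in T_pZ(7,8)$. As $V(x)\notin K_s$, we have $W=\Lambda\Delta^2$ near $V(x)$. Therefore $\Delta(\zeta)\leq(W(\zeta)/\Lambda)^{1/2}+C(x,\Lambda)|\zeta-V(x)|^2$ for all $\zeta$. Inserting this in \eqref{Rbound} and using $F_1(z)\leq\Lambda|\xi|^2$ proves (v).
\end{proof}

The excess of a map $u\in\WW^{1,2}(Q_6,\RN)$ relative to the Cantor model is
$$
E_1(u)=\int_{Q_6}F_1(Du)\,\dd x+\int_{Z(5,6)}|Du'-DU|^2\,\dd x .
$$

\begin{lemma}\label{lem:propagate}
If $E_1(u)\leq1$, then $\int_{Z_*}|Du-V|^2\,\dd x\lesssim E_1(u)^{1/2}$.
\end{lemma}
\begin{proof}
Let $e=E_1(u)$ and let $\Gamma$ be a slab with chosen direction $i$. Let $\Psi$ be the $i$-th component of the part of $U-u'$ that belongs to $\chi_\Gamma(y-b)$. Then $\p_i\Psi=\mu_\Gamma(Du)$ on $\Gamma$. By Poincar\'e's inequality, $\|\Psi-c\|_{\LL^2(Z(5,6))}\lesssim e^{1/2}$ for some constant $c$.

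Take $\eta=\eta(x_i)$ with compact support in $I_6$, values in $[0,1]$, and $\eta=1$ on $I_5$. Both ends of $\Gamma$ lie in $Z(5,6)$, so
$$
\int_\Gamma\eta\,\mu_\Gamma(Du)\,\dd x=-\int_\Gamma\p_i\eta\,(\Psi-c)\,\dd x\lesssim e^{1/2}.
$$
On $\Gamma\cap Z(5,6)$ we have $|\mu_\Gamma(Du)|\leq|Du'-DU|$. It follows that
$$
\int_\Gamma\bar\mu_\Gamma(Du)\,\dd x\lesssim e^{1/2}.
$$
The slabs cover $O$. By Lemmas \ref{lem:pointwise}(i) and \ref{lem:necas} there are $\lambda,c'$ with $\int_O|X(Du)-\lambda x-c'|^2\dd x\lesssim e^{1/2}$. On $Z(5,6)\subset O$ we have $|X(Du)-x|\lesssim|Du'-DU|$, so the same bound holds with $\lambda=1$ and $c'=0$. Lemma \ref{lem:pointwise}(ii) completes the proof.
\end{proof}

The square root in Lemma \ref{lem:propagate} can be removed if the model is allowed to move.

\begin{lemma}\label{lem:rigid}
Let $4\leq\alpha<\alpha'<\beta'<\beta\leq9$, and put $Z=T_pZ(\alpha,\beta)$, $Z'=T_pZ(\alpha',\beta')$. There is $\delta>0$, independent of $\Lambda$, with the following property. If $Y=\int_Z|Du-V|^2\dd x\leq\delta$, then there is a homothety $g$ with $|g-\id|\lesssim Y^{1/2}$ and $g(Z')\subset Z$ such that
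$$
\int_{Z'}|Du^g-V|^2\,\dd x\lesssim\int_ZF_1(Du)\,\dd x+Y^3 .
$$
\end{lemma}
\begin{proof}
Let $e=\int_ZF_1(Du)\,\dd x$. We may assume that $e\leq1$. Fix $q\in(1,2)$ with $q\geq2n/(n+2)$. Since $\min\{t,t^2\}^q\leq t^2$, Lemma \ref{lem:pointwise}(iv) gives
$$
\|R_x(Du-V)\|_{\LL^q(Z)}\lesssim e^{1/2}+Y^{1/q}.
$$
Take $h$ from Lemma \ref{lem:korn} for the map $u-v$, and put $g_0=\id+h$. Then $|g_0-\id|\lesssim Y^{1/2}$ and $|V\circ g_0-V-DV[h]|\lesssim Y$. By the Sobolev--Poincar\'e inequality, $\phi=u-v^{g_0}$ satisfies
$$
\|\phi-(\phi)_Z\|_{\LL^2(Z)}\lesssim\|D\phi\|_{\LL^q(Z)}\lesssim e^{1/2}+Y^{1/q}.
$$

Choose a shell $Z''$ with $Z'\Subset Z''\Subset Z$. Cover it by finitely many balls whose doubles are compactly contained in $Z$ and in some slab $\Gamma$. If $\delta$ is small, $g_0$ maps each doubled ball into $Z_*\cap\Gamma$. Apply Lemma \ref{lem:pointwise}(iii) at the point $g_0(x)$, multiply by the square of a cut-off function, and use \eqref{null}. This yields
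$$
\int_{Z''}|D\phi|^2\,\dd x\lesssim e+Y^{2/q}.
$$
Taking $g=g_0^{-1}$, we have proved the lemma with $Y^{2/q}$ in place of $Y^3$. The new distance to the model is also $\lesssim Y$, so the argument can be repeated. Doing so $k$ times on nested shells, with $(2/q)^k\geq3$, proves the lemma.
\end{proof}

\section{Excess decay and stable singularities}
We begin with the conical model. Let $F$ be a convex modification of $F_0$. Call $u\in\WW^{1,2}(B_1,\RN)$ \emph{$\ep$-minimizing} if
$$
\int_BF(Du)\,\dd x\leq\int_BF(D\tilde u)\,\dd x+\ep\int_B\bigl(2+|Du|^2+|D\tilde u|^2\bigr)\,\dd x
$$
for all balls $B\subset B_1$ and all $\tilde u\in u+\WW^{1,2}_0(B,\RN)$. This property is preserved by rescaling. The excess is $E_0(u)=\fint_{B_1}|Du-Du_0|^2\,\dd x$.

\begin{prop}\label{prop:decay0}
There are $\tau\in(0,\frac18)$ and $\delta,C>0$ with the following property. If $u$ is $\ep$-minimizing and $\ep,E_0(u)\leq\delta$, then for some $x_0\in B_{1/2}$ the homothety $g(x)=x_0+\tau x$ satisfies
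$$
E_0(u^g)\leq\tfrac12E_0(u)+C\ep .
$$
\end{prop}
\begin{proof}
Suppose that this fails for some $\tau$. Then there are $\ep_j$-minimizing maps $u_j$ with $t_j^2=E_0(u_j)\to0$ that violate the inequality with $C=j$ for every $x_0$. The choice $x_0=0$ shows that $t_j>0$ and $\ep_j=o(t_j^2)$. After subtracting constants and passing to a subsequence,
$$
\phi_j=(u_j-u_0)/t_j\wc\phi\quad\text{in }\WW^{1,2}(B_1),\qquad\fint_{B_1}|D\phi|^2\dd x\leq1 .
$$

Let $G_j(x,\xi)=t_j^{-2}G(x/|x|,t_j\xi)$. By \eqref{shift}, $\phi_j$ minimizes $\int G_j(x,D\,\cdot)\,\dd x$ up to an error $o(1)$, among competitors bounded in $\WW^{1,2}$. By Lemma \ref{lem:G} the $G_j$ are convex, satisfy $0\leq G_j\leq C|\xi|^2$, and converge pointwise to the quadratic form $G_\infty=L+J$. Their subgradients at $D\phi$ therefore converge in $\LL^2$, and hence
$$
\liminf_{j\to\infty}\int_{B_s}G_j(x,D\phi_j)\,\dd x\geq\int_{B_s}G_\infty(x,D\phi)\,\dd x .
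$$
Let $s<1$ and $\tilde\phi\in\phi+\WW^{1,2}_0(B_s,\RN)$, extended by $\phi$. Choose disjoint closed annuli $S_k\subset B_1\setminus\overline{B_s}$ that approach $\p B_s$. Let $\eta_k$ equal $1$ on the inner side of $S_k$ and $0$ on its outer side. Comparing $\phi_j$ with $\eta_k\tilde\phi+(1-\eta_k)\phi_j$ and using Lemma \ref{lem:slice}, we find
$$
\int_{B_s}G_\infty(x,D\phi)\,\dd x\leq\int_{B_s}G_\infty(x,D\tilde\phi)\,\dd x .
$$
Since $L$ is a null Lagrangian, Proposition \ref{prop:linear} applies to $\phi$. So there are $c,e$ with
$$
\int_{B_{3\tau}}|\phi-c-\p_eu_0|^2\dd x\leq C\tau^{n+3}.
$$

Put $x_j=-t_je$ and $\psi_j=u_j-u_0(\cdot-x_j)-t_jc$. Then $\psi_j/t_j\to\phi-c-\p_eu_0$ in $\LL^2$. Apply \eqref{shift} and Lemma \ref{lem:G} to the translated model. They show that $\psi_j$ is a quasiminimizer of the Dirichlet integral on balls $B$, up to an additive error $C\ep_j|B|$. The usual hole-filling argument \cite[Chapter 6]{Gi} gives
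$$
\fint_{B_\tau(x_j)}|D\psi_j|^2\dd x\leq C\tau^{-n-2}\int_{B_{2\tau}(x_j)}|\psi_j|^2\dd x+C\ep_j\leq\bigl(C\tau+o(1)\bigr)t_j^2 ,
$$
with $C$ independent of $\tau$. The left side is $E_0(u_j^g)$ for $x_0=x_j$. This is a contradiction if $\tau$ is small.
\end{proof}

We turn to the Cantor model. Let $F$ be a modification of $F_1$ that is invariant under $\sigma$. Then
\begin{equation}\label{upper}
F(A+\xi)\leq C|\xi|^2\ \text{ for }A\in K_1,\qquad F(A+\xi)\leq|\xi|^2\ \text{ for }A\in K_s\text{ and small }|\xi| .
\end{equation}
Call $u\in\WW^{1,2}(Q_6,\RN)$ \emph{$\ep$-quasiminimizing} if
\begin{equation}\label{quasi}
\int_QF_1(Du)\,\dd x\leq2\int_QF(D\tilde u)\,\dd x+\ep|Q|
\end{equation}
for all cubes $Q\subset Q_6$ and all $\tilde u\in u+\WW^{1,2}_0(Q,\RN)$. This property is preserved by rescaling and by $\sigma$. In the rest of this section the constants implicit in $\lesssim$ are also independent of $F$.

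\begin{prop}\label{prop:decay1}
Let $\Lambda$ be sufficiently large. For every $F$ as above there are $\delta,C>0$ with the following property. If $u$ is $\ep$-quasiminimizing and $E_1(u)\leq\delta$, then for each $p$ there is a homothety $g$ with $|g-\id|\lesssim E_1(u)^{1/4}$ such that
$$
E_1\bigl(\sigma u^{g\circ T_p}\bigr)\leq\tfrac12E_1(u)+C\ep .
$$
\end{prop}
\begin{proof}
Let $e=E_1(u)$ and $Z=T_pZ(\frac92,\frac{17}2)$. By Lemmas \ref{lem:propagate} and \ref{lem:rigid} there is a homothety $g_1$ with $|g_1-\id|\lesssim e^{1/4}$ such that $w=u^{g_1}$ satisfies
\begin{equation}\label{step1}
\int_Z|Dw-V|^2\,\dd x+\int_{T_pQ_9}F_1(Dw)\,\dd x\lesssim e .
\end{equation}
We claim that there is $C_*$, independent of $\Lambda$ and $F$, such that for suitable $\delta$ and $C$
\begin{equation}\label{gain}
\int_{T_pQ_7}F_1(Dw)\,\dd x\leq\frac{C_*}{\Lambda}\,e+C\ep .
\end{equation}

Suppose that \eqref{gain} fails for some $C_*$. Then there are maps $w_j$ with $e_j=t_j^2\to0$ that violate it with $C=j$. By \eqref{step1} we have $t_j>0$ and $\ep_j=o(t_j^2)$. After subtracting constants and passing to a subsequence, $(w_j-v)/t_j\wc\phi$ in $\WW^{1,2}(Z)$.

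Let $S=T_pZ(7,8)$ be the stiff shell. Apply Lemma \ref{lem:pointwise}(v) with $z=Dw_j(x)$ and divide by $t_j$. The last term tends to zero in $\LL^1_{\mathrm{loc}}(S)$, and the other term is controlled by \eqref{step1}. Therefore
$$
\int_S|R_xD\phi|^2\,\dd x\lesssim\Lambda^{-1}.
$$
Take $h$ from Lemma \ref{lem:korn} on $S$, with $q=2$, and put $\gamma_j=\id+t_jh$. Choose constants $c_j$ so that $\psi_j=(w_j-u_1^{\gamma_j}-c_j)/t_j$ has mean zero on $S$. Since $u_1=v$ near $\overline S$, we have
$$
\psi_j\wc\psi\quad\text{in }\WW^{1,2}(S),\qquad D\psi=D\phi-DV[h],\qquad\|\psi\|^2_{\WW^{1,2}(S)}\lesssim\Lambda^{-1}.
$$
Extend $\psi$ to $T_pQ_8$ so that it vanishes on $T_pQ_6$ and the last bound is retained.

Let $S_k=T_p\overline{Z(\theta_k,\theta_k')}$ be disjoint shells in $S$ with $\theta_k'\searrow7$. Let $\eta_k$ equal $1$ on $T_pQ_{\theta_k}$ and $0$ outside $T_pQ_{\theta_k'}$. On the cube $T_pQ_{\theta'_k}$ we compare $w_j$ with
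$$
\tilde w_j=u_1^{\gamma_j}+c_j+t_j\bigl(\eta_k\psi+(1-\eta_k)\psi_j\bigr).
$$
On $T_pQ_6$ the gradient of $\tilde w_j$ lies in $K_1$, so this cube contributes no energy. For $x\in T_pZ(6,7)$ we have $Du_1^{\gamma_j}(x)\in K_s$ when $j$ is large. By \eqref{upper} and Fatou's lemma,
$$
\limsup_{j\to\infty}t_j^{-2}\int_{T_pZ(6,7)}F(D\tilde w_j)\,\dd x\leq\int_{T_pZ(6,7)}|D\psi|^2\,\dd x\lesssim\Lambda^{-1}.
$$
By \eqref{upper} and Lemma \ref{lem:slice}, the corresponding upper limit over $T_pZ(7,\theta_k')$ tends to zero as $k\to\infty$. So \eqref{quasi} gives
$$
\limsup_{j\to\infty}t_j^{-2}\int_{T_pQ_7}F_1(Dw_j)\,\dd x\lesssim\Lambda^{-1}.
$$
This is a contradiction if $C_*$ exceeds the implicit constant, and \eqref{gain} is proved.

Now apply Lemma \ref{lem:rigid} to $w$ on the shells $T_pZ(\frac92,7)$ and $T_pZ(5,6)$. Here $Y\lesssim e$ by \eqref{step1}. We obtain $g_2$ with $|g_2-\id|\lesssim e^{1/2}$, and $g_2(T_pQ_6)\subset T_pQ_7$ if $\delta$ is small. The second block of $V\circ T_p$ on $Z(5,6)$ is $DU$. Hence $g=g_1\circ g_2$ satisfies
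$$
E_1\bigl(\sigma u^{g\circ T_p}\bigr)\lesssim\int_{T_pQ_7}F_1(Dw)\,\dd x+e^3\leq\frac{C_*}{\Lambda}\,e+C\ep+e^3 .
$$
It remains to choose first $\Lambda$ large and then $\delta$ small.
\end{proof}
From now on $\Lambda$ is fixed in the Cantor model so that Proposition \ref{prop:decay1} holds.

\begin{theorem}\label{thm:models}
\begin{enumerate}[(i)]
\item Every convex modification of $F_0$ has stable singularities.
\item Every modification of $F_1$ has stable singularities of dimension at least $d$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $F$ be the modification. Both assertions are invariant under homotheties of $\Omega$. Throughout, $\tilde F$, $g$ and $u$ are as in Definition \ref{def:stable}. We let $\delta'$ be a small positive number, and choose $\ep$ small in terms of $\delta'$.

(i) Assume that $B_1\subset\Omega$ and take $g_0=u_0$. Comparing $u$ with $g$ and using \eqref{shift} and Lemma \ref{lem:G}, we get $E_0(u)\leq C\ep\leq\delta'$. Also $u$ is $\ep$-minimizing. If $C\ep\leq\delta'/2$, Proposition \ref{prop:decay0} can be applied indefinitely. It produces nested balls $B_{\tau^k}(x_k)$ with
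$$
\fint_{B_{\tau^k}(x_k)}|Du-Du_0(\cdot-x_k)|^2\,\dd x\leq\delta' .
$$
As $Du_0$ is not constant, for small $\delta'$ the mean square oscillation of $Du$ on these balls is bounded below by a positive constant. Every small ball centred at $x_\infty=\lim x_k$ contains one of them with comparable radius. Hence $x_\infty\in\Sing(u)$.

(ii) Assume that $\Omega\subset Q_5$ and that $\Omega$ contains $T_{w_0}Q_6$ for some word $w_0$. Take $g_0=u_1$. Extend $g$ to $\Rn$ with $\|g-u_1\|_{\WW^{1,2}}\leq C\ep$, and extend $u$ by $g$. By \eqref{coercive}, for small $\ep$ the inequality \eqref{quasi} holds on every open set $Q\subset\Omega$, with $C\ep$ in place of $\ep$. It remains true when $F$ is replaced by the $\sigma$-invariant modification $\max\{F,F\circ\sigma\}$.

Taking $Q=\Omega$ and $\tilde u=g$, and using \eqref{upper}, we find $E_1(u)\leq C\ep$. By Lemma \ref{lem:propagate},
$$
E_1(\sigma u^{T_p})\lesssim E_1(u)^{1/2}\qquad\text{whenever }E_1(u)\leq1 .
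$$
Applying this $|w_0|$ times gives $E_1(\sigma^{|w_0|}u^{T_{w_0}})\leq\delta'$ for small $\ep$. From this cube on, Proposition \ref{prop:decay1} can be applied indefinitely and for all $p$. We obtain homotheties $H_w$, indexed by all words, such that
\begin{gather*}
H_\emptyset=T_{w_0},\qquad H_{wp}=H_w\circ g_{wp}\circ T_p,\qquad|g_{wp}-\id|\lesssim(\delta')^{1/4},\\
E_1\bigl(\sigma^{|w_0|+|w|}u^{H_w}\bigr)\leq\delta' .
\end{gather*}

Let $r_w$ be the ratio of $H_w$. For small $\delta'$ the closed cubes $H_{wp}\overline{Q_6}$ lie in $H_wQ_6$, at mutual distance at least $\kappa r_w$, and $2^{-n/d}\leq r_{wp}/r_w\leq\frac12$. (If $d=0$, replace the lower bound by $r/2$.) Put
$$
\mathcal K=\bigcap_k\bigcup_{|w|=k}H_w\overline{Q_6}.
$$
The measure on $\mathcal K$ that gives mass $2^{-n|w|}$ to $H_w\overline{Q_6}$ gives this cube mass at most $Cr_w^d$. By the separation of the cubes, it gives every set of diameter $t$ mass at most $Ct^d$. Hence $\dim_{\mathcal H}\mathcal K\geq d$.

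Finally, $DU$ is not constant on $Z(5,6)$. So for small $\delta'$ the mean square oscillation of $Du$ on the cubes $H_wQ_6$ is bounded below by a positive constant. Every small ball centred at a point of $\mathcal K$ contains such a cube of comparable size. Therefore $\mathcal K\subset\Sing(u)$.
\end{proof}

\subsection{Extension to a dense set of integrands}
It remains to insert a small copy of a model into a given integrand. We note first that the properties in Definition \ref{def:stable} are open with respect to $\|\cdot\|$. They are also preserved when $F$ is replaced by $sF(\cdot/\eta)+P_*$, where $s,\eta>0$ and $P_*$ is the sum of an affine function and a quadratic null Lagrangian.

\begin{proof}[Proof of Theorems \ref{thm:convex} and \ref{thm:poly}]
Only density has to be proved. Let $F\in\mathscr C$ and $i=0$, or let $F\in\mathscr P$ and $i=1$.

In the first case $F-\ell|\cdot|^2$ has an affine supporting function $P_*$ at $0$. In the second case it has a supporting function $P_*$ at $0$ that is a constant plus a linear combination of minors \cite[Theorem 5.6]{Da}. The top-order part of such a combination takes positive values. Since $F$ has quadratic growth, $P_*$ therefore contains no minors of order greater than two. In both cases (H1) gives
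$$
\ell|z|^2\leq F(z)-P_*(z)\leq C_F|z|^2 .
$$

Choose $C_3$ with $|F_i|\leq C_3(1+|\cdot|^2)$, and put $s=\ell/(2C_3)$. For $\eta>0$ define
$$
F^\eta(z)=\max\Bigl\{F_i(z),\ s^{-1}\bigl(\eta^{-2}(F-P_*)(\eta z)-C_4\bigr)\Bigr\}.
$$
Here $C_4$ is independent of $\eta$, and so large that the first term is the greater one on a ball containing $K_i$ in its interior. Then $F^\eta$ is a modification of $F_i$, which is convex if $i=0$ and polyconvex if $i=1$. The second term is the greater one outside a ball that does not depend on $\eta$. Consequently
$$
\hat F=s\eta^2F^\eta(\cdot/\eta)+P_*
$$
equals $F-C_4\eta^2$ outside a compact set, and $\sup|\hat F-F|\leq C\eta^2$. By Theorem \ref{thm:models}, $\hat F$ has stable singularities, of dimension at least $d$ if $i=1$.

Now convolve $\hat F$ with a Gaussian of variance $t$ and add $t|z|^2$. Convolution preserves convexity and polyconvexity. The resulting integrand is real-analytic, has bounded second derivatives, and belongs to $\mathscr C$ or $\mathscr P$ respectively. It converges to $\hat F$ in $\|\cdot\|$ as $t\searrow0$, so by openness it inherits the stable singularities of $\hat F$ when $t$ is small. Since $\eta$ is arbitrary, the proof is complete.
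\end{proof}

\end{document}
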